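\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\rZ}{\mathrm{Z}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cP}{\mathcal{P}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}

\title{\textsc{\Large A stable Clemens--Griffiths theorem and the stable birational classes of cubic threefolds}}
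\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We prove that the intermediate Jacobians of two stably birational rationally connected complex threefolds become isomorphic after multiplication by direct factors of products of Jacobians of curves. In particular, the defect of the integral Hodge conjecture for one-cycles on the intermediate Jacobian is a stable birational invariant. The proof glues a stable birational equivalence to the transpose of its inverse. As an application, every smooth cubic threefold is universally $\CH_0$-trivial or is stably birational to only countably many smooth cubic threefolds. We also obtain an analogue for integral homological motives in any dimension.
\end{abstract}

\section{Introduction}

Let $X$ be a smooth projective rationally connected threefold over $\CC$, with intermediate Jacobian $JX$. Clemens and Griffiths \cite{CG} showed that a birational transformation changes the principally polarized abelian variety $JX$ only by Jacobians of curves. This leads both to the irrationality of smooth cubic threefolds and to their birational classification.

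Their argument does not apply to stable birational equivalence. A birational map $X\times\PP^m\dashrightarrow Y\times\PP^m$ involves centres $Z$ of higher dimension. Blowing up $Z$ adds $\rH^1(Z,\ZZ)$ to the third cohomology group, and the Picard variety of $Z$ can be any abelian variety. One is led to ask which part of $JX$ is a stable birational invariant. For threefolds stably birational to $\PP^3$, Voisin found a constraint: the minimal class of $JX$ is algebraic \cite{Voi17}. Engel, de Gaay Fortman and Schreieder proved that a very general cubic threefold violates it \cite{EGFS}.

In this paper we treat arbitrary pairs of rationally connected threefolds. We need two invariants of a complex abelian variety $A$. The first is the group $\rZ_1(A)$ of integral Hodge classes in $\rH_2(A,\ZZ)$ modulo classes of one-cycles. For the second, consider the endomorphisms $h$ of $A$ such that $\id-h$ factors through a product of Jacobians, and choose one whose image has the least possible dimension. The isogeny class of $G(A)=h(A)$ does not depend on this choice. We call $G(JX)$ the \emph{stable Griffiths component} of $X$. It vanishes if the minimal class of $JX$ is algebraic, and has dimension at least four otherwise (Proposition \ref{prop:component}).

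\begin{theorem}\label{thm:main}
Let $X$ and $Y$ be smooth projective rationally connected complex threefolds. Suppose that $X$ and $Y$ are stably birational. Then the following hold.
\begin{enumerate}
\item\label{main1} There is an isomorphism of abelian varieties
\[
JX\times P\;\cong\;JY\times Q,
\]
where $Q$ is a product of Jacobians of curves and $P$ is a direct factor of such a product.
\item\label{main2} The groups $\rZ_1(JX)$ and $\rZ_1(JY)$ are isomorphic. The minimal class of $JX$ is algebraic if and only if the minimal class of $JY$ is algebraic.
\item\label{main3} The stable Griffiths components of $X$ and $Y$ are isogenous.
\end{enumerate}
The same statements hold when $X=\prod_iX_i$ and $Y=\prod_jY_j$ are stably birational finite products of such threefolds, with $JX=\prod_iJX_i$ and $JY=\prod_jJY_j$.
\end{theorem}

\begin{remark}
The isomorphism in \ref{main1} cannot be required to respect principal polarizations. Indeed, Tschinkel and Zhang constructed stably rational smooth cubic threefolds \cite[\S5]{TZ}, and by \cite{CG} their intermediate Jacobians are not principally polarized factors of a product of Jacobians.
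\end{remark}

Recall that a smooth projective variety $X$ is \emph{universally $\CH_0$-trivial} if the degree map $\CH_0(X_L)\to\ZZ$ is an isomorphism for every field $L\supset\CC$. Theorem \ref{thm:main} has the following consequence, in which no generality assumption is made.

\begin{theorem}\label{thm:cubic}
Let $X$ be a smooth complex cubic threefold that is not universally $\CH_0$-trivial. Up to isomorphism, at most countably many smooth cubic threefolds are stably birational to $X$.
\end{theorem}

Shinder asked how to decide whether the members of a family are all stably birational to each other \cite[Question 1.1]{Shi}. For very general hypersurfaces, this was studied by degeneration in \cite{Shi,Sch}. By Theorem \ref{thm:cubic}, a non-isotrivial family of smooth cubic threefolds, however special, can have this property only if all its members are universally $\CH_0$-trivial. A second consequence of Theorem \ref{thm:main} concerns products.

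\begin{corollary}\label{cor:products}
Let $X_1,\dotsc,X_r$ be smooth projective rationally connected complex threefolds. Suppose that their intermediate Jacobians are simple and pairwise non-isogenous, and that none of their minimal classes is algebraic. Then the varieties
\[
X_1^{n_1}\times\dotsb\times X_r^{n_r},\qquad (n_1,\dotsc,n_r)\in\ZZ_{\geq0}^r,
\]
are pairwise not stably birational, and the classes $[X_i]$ are algebraically independent in the ring $K_0(\mathrm{Var}_\CC)/(\mathbb L)$. This applies to a very general $r$-tuple of cubic threefolds.
\end{corollary}

The closest earlier result is a recent theorem of Voisin \cite[Theorem 1.3]{Voi26}: a very general cubic threefold is isomorphic to every smooth cubic threefold that is stably birational to it. She has related results for quartic threefolds and for sextic and quartic double solids. Her proof passes through an isogeny of intermediate Jacobians and a generic Torelli theorem up to isogeny. For a very general cubic, her conclusion is stronger than that of Theorem \ref{thm:cubic}. The point of Theorem \ref{thm:main} is that it gives an integral isomorphism, for every rationally connected threefold. This tells us how much of a non-simple intermediate Jacobian survives stabilization, which is what Theorem \ref{thm:cubic} requires. A common isogeny factor of dimension three would not be enough, see Remark \ref{rem:sharp}.

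\medskip

Let us outline the proof of Theorem \ref{thm:main}. A stable birational equivalence gives a correspondence between $X$ and $Y$ that is invertible modulo the ideal $\cI$ of correspondences not dominating their source. This is the ideal that defines the birational motives of Kahn and Sujatha \cite{KS}. Since $X$ and $Y$ have the same dimension, we may transpose, and obtain a second isomorphism modulo the ideal $\cI'$ of correspondences not dominating their target. Elements of either ideal factor through surfaces, whose Picard varieties are arbitrary. However, two surfaces in a threefold meet in a curve, and for this reason the product $\cI\cI'$ factors through Jacobians. This use of intersections of surfaces goes back to Voisin's work on the decomposition of the diagonal \cite{Voi17}. We show that the two isomorphisms can be glued to an isomorphism modulo $\cI\cI'$. The obstruction to doing so is a unit in a finite ring, and it can always be removed.

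To pass from \ref{main1} to curve classes, we use the theorem of Beckmann and de Gaay Fortman that products of Jacobians satisfy the integral Hodge conjecture for one-cycles \cite{BdGF}. The resulting picture resembles the one for rational surfaces over non-closed fields, where the geometric Picard group modulo permutation modules is a stable birational invariant \cite{CTS}.

\medskip

The gluing argument works in every dimension. We write $M_{\mathrm{hom}}(X)$ for the motive of $X$ with integer coefficients modulo homological equivalence.

\begin{theorem}\label{thm:higher}
Let $X$ and $Y$ be stably birational smooth projective complex varieties of the same dimension $n\geq2$, with $\CH_0(X)=\ZZ$. There are smooth projective varieties $Z$ and $Z'$ of dimension $n-2$, not necessarily connected, and a direct summand $P$ of $M_{\mathrm{hom}}(Z')(1)$, such that
\[
M_{\mathrm{hom}}(X)\oplus P\;\cong\;M_{\mathrm{hom}}(Y)\oplus M_{\mathrm{hom}}(Z)(1).
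\]
\end{theorem}

Thus, up to direct summands, a stable birational equivalence affects the integral cohomology and its Hodge structure in the same way as a chain of blow-ups and blow-downs in dimension $n$.

\section{Notation}

\begin{itemize}
\item We work over $\CC$. Smooth projective varieties are equidimensional. They need not be connected, except when we call them rationally connected or stably birational.

\item A \emph{correspondence} from $X$ to $Y$ is an element $\Gamma\in\CH_{\dim X}(X\times Y)$. If $\dim X=\dim Y$, its transpose $\Gamma^t$ is a correspondence from $Y$ to $X$. We use covariant Chow motives with integer coefficients, so that
\[
\Hom\bigl(M(X)(a),M(Y)(b)\bigr)=\CH_{\dim X+a-b}(X\times Y).
\]
Homological motives are defined by replacing these groups by their images in integral singular cohomology. Both categories are taken to be idempotent complete.

\item Let $X$ be a finite product, or a finite disjoint union, of smooth projective rationally connected threefolds $X_i$. Then $JX$ is the abelian variety with $\rH_1(JX,\ZZ)=\rH_3(X,\ZZ)(-1)/\text{torsion}$. Since $\rH_1(X_i,\QQ)=0$, we have $JX=\prod_iJX_i$ in both cases.

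\item The \emph{minimal class} of a principally polarized abelian variety $(A,\theta)$ of dimension $g$ is $\gamma=\theta^{g-1}/(g-1)!\in\rH_2(A,\ZZ)$. We put $\gamma=0$ if $g=0$. We call $B$ an \emph{isogeny factor} of $A$ if there is a homomorphism $B\to A$ with finite kernel, or equivalently a surjective homomorphism $A\to B$.

\item Ideals in additive categories are two-sided. The product $\cI\cI'$ consists of the finite sums of composites $a\circ b$ with $a\in\cI$ and $b\in\cI'$. Two objects are \emph{isomorphic modulo $\cI$} if they are isomorphic in the quotient category.
\end{itemize}

\section{Abelian varieties modulo Jacobians}\label{sec:abelian}

The homomorphisms that factor through a product of Jacobians of smooth projective curves form an ideal $\cJ$ in the category of complex abelian varieties. In this section we show that all three assertions of Theorem \ref{thm:main} follow once $JX$ and $JY$ are known to be isomorphic modulo $\cJ$.

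\subsection{Isomorphisms modulo Jacobians and curve classes}

The first lemma is a standard fact about stable categories.

\begin{lemma}\label{lem:split}
Let $\cP$ be a class of objects, closed under finite direct sums, in an idempotent complete additive category. Suppose that $A$ and $B$ are isomorphic modulo the ideal of morphisms factoring through an object of $\cP$. Then $A\oplus P\cong B\oplus Q$, where $Q\in\cP$ and $P$ is a direct summand of an object of $\cP$.
\end{lemma}

\begin{proof}
Let $\varphi\colon A\to B$ and $\psi\colon B\to A$ be mutually inverse modulo the ideal. Write $\id-\psi\varphi=\beta\alpha$ with $\alpha\colon A\to Q$, $\beta\colon Q\to A$ and $Q\in\cP$. Then $(\varphi,\alpha)\colon A\to B\oplus Q$ has the left inverse $(\psi,\beta)$, so its image has a complement $P$. In the quotient category $Q$ is zero and $(\varphi,\alpha)$ is an isomorphism, so $P$ is zero there. This means that $\id_P$ factors through an object of $\cP$.
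\end{proof}

We shall use two known cases of the integral Hodge conjecture.

\begin{theorem}\label{thm:known}
Let $A$ be a complex abelian variety. Then $\rZ_1(A)=0$ in each of the following cases.
\begin{enumerate}
\item\label{known1} \textnormal{(Beckmann--de Gaay Fortman \cite[Theorem 1.2]{BdGF})} $A$ is a product of Jacobians of curves.
\item\label{known2} \textnormal{(Grabowski \cite{Gra}, see also \cite{Tot})} $A$ has dimension at most three.
\end{enumerate}
\end{theorem}

Pushforward makes $\rZ_1$ a functor on abelian varieties. It is not additive, but it has the following property.

\begin{proposition}\label{prop:Z1}
If $h\in\End(A)$ satisfies $h\equiv\id$ modulo $\cJ$, then $h_*$ is the identity of $\rZ_1(A)$. Consequently, if $A$ and $B$ are isomorphic modulo $\cJ$, then $\rZ_1(A)\cong\rZ_1(B)$.
\end{proposition}

\begin{proof}
Write $h=\id+\beta\alpha$, with $\alpha\colon A\to Q$, $\beta\colon Q\to A$ and $Q=\prod_kJ(C_k)$. Define $i,i_0\colon A\to A\times Q$ and $s\colon A\times Q\to A$ by
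\[
i(a)=(a,\alpha(a)),\qquad i_0(a)=(a,0),\qquad s(a,q)=a+\beta(q).
\]
Then $si=h$ and $si_0=\id$. Let $z\in\rH_2(A,\ZZ)$ be a Hodge class. It suffices to show that $w=i_*z-i_{0*}z$ is algebraic, because $h_*z-z=s_*w$. The class $w$ projects to zero in $\rH_2(A,\ZZ)$, so
\[
w\in\rH_2(Q,\ZZ)\oplus\bigoplus_k\rH_1(A,\ZZ)\otimes\rH_1(C_k,\ZZ),
\]
and each of its components is an integral Hodge class. The first component is algebraic by Theorem \ref{thm:known}.\ref{known1}.

By Poincar\'e duality on $C_k$, a Hodge class $w_k\in\rH_1(A,\ZZ)\otimes\rH_1(C_k,\ZZ)$ is a morphism of Hodge structures $\rH_1(C_k,\ZZ)\to\rH_1(A,\ZZ)$. It is therefore induced by a morphism $u\colon C_k\to A$. The K\"unneth components of the graph of $u$ in $A\times C_k$ are $u_*[C_k]\otimes[\mathrm{pt}]$, $\pm w_k$ and $[\mathrm{pt}]\otimes[C_k]$. Hence $w_k$ is algebraic on $A\times C_k$, and so is its image in $A\times Q$.
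\end{proof}

The next lemma is essentially contained in \cite[Proposition 2.1]{Voi22} and \cite{BdGF}.

\begin{lemma}\label{lem:minimal}
Let $(A,\theta)$ be a principally polarized abelian variety with minimal class $\gamma$.
\begin{enumerate}
\item\label{min1} If $m\in\ZZ$ and $m\gamma$ is algebraic, then $m\cdot\id_A\in\cJ$. In particular, the ring $\End(A)/\cJ$ is finite.
\item\label{min2} The class $\gamma$ is algebraic if and only if $\id_A\in\cJ$, if and only if $\rZ_1(A)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $g=\dim A>0$. Write $m\gamma=\sum_kn_k\,j_{k*}[C_k]$, with $C_k$ smooth projective curves and $j_k\colon C_k\to A$ morphisms. For $a\in\rH^1(A,\ZZ)$, we have
\[
m\,(a\cap\gamma)=\sum_kn_k\,j_{k*}\bigl(j_k^*a\cap[C_k]\bigr).
\]
Since $\theta$ is principal, $a\mapsto a\cap\gamma$ is an isomorphism of Hodge structures $\rH^1(A,\ZZ)(1)\to\rH_1(A,\ZZ)$. Hence multiplication by $m$ on $\rH_1(A,\ZZ)$ factors through the Hodge structure $\bigoplus_k\rH_1(C_k,\ZZ)$. As one can always take $m=(g-1)!$, this proves \ref{min1}.

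If $\gamma$ is algebraic, then $\id_A\in\cJ$ by \ref{min1}. If $\id_A\in\cJ$, then Proposition \ref{prop:Z1} applies to $h=0$ and gives $\rZ_1(A)=0$. Finally, if $\rZ_1(A)=0$, then $\gamma$ is algebraic.
\end{proof}

\subsection{The stable Griffiths component}

\begin{definition}
Let $A$ be an abelian variety. Among the endomorphisms of $A$ that are congruent to $\id$ modulo $\cJ$, let $h_A$ be one whose image has minimal dimension. We put $G(A)=h_A(A)$.
\end{definition}

\begin{proposition}\label{prop:component}
Let $A$ and $B$ be complex abelian varieties.
\begin{enumerate}
\item\label{comp1} If $A$ and $B$ are isomorphic modulo $\cJ$, then $G(A)$ and $G(B)$ are isogenous, for any choice of $h_A$ and $h_B$. In particular, the isogeny class of $G(A)$ is well defined.
\item\label{comp2} Suppose that $A$ is principally polarized. If its minimal class is algebraic, then $G(A)=0$. Otherwise, $\dim G(A)\geq4$.
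\end{enumerate}
\end{proposition}

\begin{proof}
\ref{comp1}. Let $\varphi\colon A\to B$ and $\psi\colon B\to A$ be mutually inverse modulo $\cJ$. The endomorphism $h_A\psi h_B\varphi$ is congruent to $\id$, and its image is contained in $G(A)$. By minimality, the image equals $G(A)$. Thus $h_A\psi$ maps $G(B)$ onto $G(A)$. By symmetry, $G(A)$ also surjects onto $G(B)$, so the two are isogenous.

\ref{comp2}. If the minimal class is algebraic, then $0\equiv\id$ by Lemma \ref{lem:minimal}, so $G(A)=0$. In general, Proposition \ref{prop:Z1} shows that the identity of $\rZ_1(A)$ factors through $\rZ_1(G(A))$. If $\dim G(A)\leq3$, the latter group vanishes by Theorem \ref{thm:known}.\ref{known2}. Then $\rZ_1(A)=0$, and the minimal class is algebraic.
\end{proof}

\section{Correspondences between stably birational varieties}\label{sec:corr}

We now construct the isomorphism modulo $\cJ$ required by Section \ref{sec:abelian}. The first two subsections apply in any dimension and will be used again in Section \ref{sec:higher}.

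\subsection{Negligible correspondences and their transposes}

\begin{definition}
A correspondence from $X$ to $Y$ is \emph{negligible} if it is represented by a cycle supported on $D\times Y$, for some nowhere dense closed subset $D\subset X$.
\end{definition}

The following properties are well known, see \cite{KS} and \cite{BS}.

\begin{lemma}\label{lem:negligible}
\leavevmode
\begin{enumerate}
\item\label{neg1} The negligible correspondences form an ideal in the category of smooth projective varieties and correspondences.
\item\label{neg2} Stably birational varieties are isomorphic modulo this ideal.
\item\label{neg3} If $X$ is connected with $\CH_0(X)=\ZZ$ and $x\in X(\CC)$, then $N(\Delta_X-X\times x)$ is negligible for some integer $N>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
We claim that $\Gamma$ is negligible if and only if $\Gamma_*\colon\CH_0(X_L)\to\CH_0(Y_L)$ vanishes for all fields $L\supset\CC$. We may assume that $X$ is connected. If $\Gamma$ is supported on $D\times Y$, then $\Gamma_*=0$, because every zero-cycle on $X_L$ can be moved away from $D_L$. Conversely, let $L=\CC(X)$ and let $\eta\in X(L)$ be the generic point. Then $\Gamma_*\eta$ is the restriction of $\Gamma$ to the generic fibre of $X\times Y\to X$. If it vanishes, then $\Gamma$ is negligible by the localization sequence. This proves the claim, and \ref{neg1} follows.

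If $\Gamma$ is the closure of the graph of a birational map $X\dashrightarrow Y$, then $\Gamma^t\circ\Gamma$ fixes $\eta$. Hence $\Gamma^t\circ\Gamma-\Delta_X$ is negligible, and by symmetry so is $\Gamma\circ\Gamma^t-\Delta_Y$. Moreover, the projection $X\times\PP^m\to X$ and a constant section induce mutually inverse maps on $\CH_0$ over every $L$. This gives \ref{neg2}. Statement \ref{neg3} is the decomposition of the diagonal of Bloch and Srinivas \cite[Proposition 1]{BS}.
\end{proof}

\begin{lemma}\label{lem:product}
Let $X$, $Y$ and $W$ be smooth projective varieties of dimension $n\geq2$. Let $\Gamma$ be a correspondence from $X$ to $Y$ whose transpose is negligible, and let $\Gamma'$ be a negligible correspondence from $Y$ to $W$. Then $\Gamma'\circ\Gamma\colon M(X)\to M(W)$ factors through $M(V)(1)$, for some smooth projective variety $V$ of dimension $n-2$.
\end{lemma}

\begin{proof}
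Represent $\Gamma$ by a cycle $\sum_k m_k\Gamma_k$, where each $\Gamma_k$ is a subvariety whose image $E_k\subset Y$ has dimension $e_k<n$. Let $\widetilde E_k\to E_k$ be a projective resolution. Since $\Gamma_k$ dominates $E_k$, it has a birational lift to $X\times\widetilde E_k$. Put
\[
T=\bigsqcup_k\widetilde E_k\times\PP^{n-1-e_k},
\]
and let $i\colon T\to Y$ be the natural map. Then $T$ is smooth projective of dimension $n-1$, and $\Gamma$ is the pushforward of a cycle on $X\times T$. In other words, $\Gamma$ factors through $i_*\colon M(T)\to M(Y)$.

Apply the same construction to the transpose of $\Gamma'$. We obtain a morphism $j\colon S\to Y$, with $S$ smooth projective of dimension $n-1$, such that $\Gamma'$ factors through $j^*\colon M(Y)\to M(S)(1)$. It remains to factor the morphism
\[
j^*\circ i_*\in\Hom\bigl(M(T),M(S)(1)\bigr)=\CH_{n-2}(T\times S).
\]
Resolve the components of a cycle that represents it. This gives $j^*\circ i_*=\sum_l n_l\,(p_l,q_l)_*[V_l]$, with $V_l$ smooth projective of dimension $n-2$ and with morphisms $p_l\colon V_l\to T$ and $q_l\colon V_l\to S$. The class $(p_l,q_l)_*[V_l]$ is the composite
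\[
M(T)\xrightarrow{\ p_l^*\ }M(V_l)(1)\xrightarrow{\ q_{l*}\ }M(S)(1).
\]
We may therefore take $V=\bigsqcup_lV_l$.
\end{proof}

\subsection{Gluing isomorphisms modulo two ideals}

The next lemma is a form of the Chinese remainder theorem. The two ideals are not assumed to be coprime, and the two isomorphisms are not assumed to be compatible.

\begin{lemma}\label{lem:glue}
Let $\cI$ and $\cI'$ be ideals in an additive category, let $X$ and $Y$ be objects, and put $R=\End(X)$. Assume that:
\begin{enumerate}
\item\label{glue1} the abelian group $R$ is finitely generated, and the torsion subgroup of $R/\cI$ maps onto $R/(\cI+\cI')$;
\item\label{glue2} the objects $X$ and $Y$ are isomorphic modulo $\cI$, and also modulo $\cI'$.
\end{enumerate}
Then $X$ and $Y$ are isomorphic modulo $\cI\cI'$.
\end{lemma}

\begin{proof}
\textbf{Step one}: \emph{every unit $u$ of $R/(\cI+\cI')$ lifts to a unit of $R/\cI$.} The torsion subgroup of $R/\cI$ is a finite ideal, and by \ref{glue1} it contains a lift $x$ of $u$. The powers of $x$ form a finite set, so $e=x^k$ is idempotent for some $k\geq2$. The image of $e$ in $R/(\cI+\cI')$ is an invertible idempotent, hence equals $1$. Therefore $ex+1-e$ lifts $u$. It is a unit, with inverse $ex^{k-1}+1-e$.

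\medskip
\noindent
\textbf{Step two}: \emph{there is a morphism $\varphi\colon X\to Y$ that is invertible modulo $\cI$ and modulo $\cI'$.} Let $f\colon X\to Y$ have an inverse $g$ modulo $\cI$, and let $f'\colon X\to Y$ be invertible modulo $\cI'$. Then $gf'$ is a unit modulo $\cI+\cI'$. By step one, there is an element $v\in R$, invertible modulo $\cI$, with $v\equiv gf'$ modulo $\cI+\cI'$. It follows that $fv-f'=a+b$, with $a\in\cI$ and $b\in\cI'$. The morphism
\[
\varphi=fv-a=f'+b
\]
has the required property.

\medskip
\noindent
\textbf{Step three}: \emph{the morphism $\varphi$ is invertible modulo $\cI\cI'$.} Let $\psi_1$ be an inverse of $\varphi$ modulo $\cI$, and let $\psi_2$ be an inverse modulo $\cI'$. Put $\psi=\psi_1+\psi_2-\psi_1\varphi\psi_2$. Then
\[
\id-\psi\varphi=(\id-\psi_1\varphi)(\id-\psi_2\varphi)
\quad\text{and}\quad
\id-\varphi\psi=(\id-\varphi\psi_1)(\id-\varphi\psi_2),
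\]
and both right hand sides lie in $\cI\cI'$.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We treat products $X=\prod_iX_i$ and $Y=\prod_jY_j$ directly.

Let $\cC$ be the following additive category. Its objects are the finite disjoint unions of smooth projective rationally connected threefolds. A morphism from $U$ to $U'$ is a homomorphism $JU\to JU'$ induced by a correspondence. The actions of $\Gamma$ and $\Gamma^t$ on $\rH_3$ are adjoint for the intersection pairings. Hence transposition is well defined on $\cC$, and it reverses composition. Let $\cI$ consist of the morphisms induced by negligible correspondences, and let $\cI'$ consist of their transposes. Both are ideals by Lemma \ref{lem:negligible}.\ref{neg1}.

For a smooth projective curve $C$, the functor $\rH_3$ sends $M(C)(1)$ to the Hodge structure $\rH_1(C,\ZZ)(1)$. Lemma \ref{lem:product} with $n=3$ therefore gives
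\begin{equation}\label{eq:product}
\cI\cI'\subset\cJ.
\end{equation}

Put $X'=\bigsqcup_iX_i$ and $Y'=\bigsqcup_jY_j$. We check the hypotheses of Lemma \ref{lem:glue} for these two objects of $\cC$.

The group $\End_\cC(X')\subset\End(JX')$ is finitely generated. We have $\CH_0(X_i)=\ZZ$, and a correspondence of the form $X_i\times x$ acts as zero on $\rH_3(X_i,\ZZ)$. By Lemma \ref{lem:negligible}.\ref{neg3}, some positive multiple of $\id_{X'}$ lies in $\cI$. Thus $\End_\cC(X')/\cI$ is torsion, and the first hypothesis holds.

For the second, choose base points on the $X_i$. They define a morphism $\iota_X\colon X'\to X$. Let $\pi_X$ be the correspondence from $X$ to $X'$ given by the sum of the graphs of the projections. As $\rH_1(X_i,\QQ)=0$, the K\"unneth formula shows that $\iota_X$ and $\pi_X$ induce mutually inverse isomorphisms on $\rH_3$ modulo torsion. Define $\iota_Y$ and $\pi_Y$ in the same way. By Lemma \ref{lem:negligible}.\ref{neg2}, there are correspondences $\Gamma$ from $X$ to $Y$ and $\Gamma'$ from $Y$ to $X$ such that $\Gamma'\circ\Gamma-\Delta_X$ and $\Gamma\circ\Gamma'-\Delta_Y$ are negligible. Consider the morphisms
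\[
f=(\pi_Y\circ\Gamma\circ\iota_X)_*\colon X'\to Y',
\qquad
g=(\pi_X\circ\Gamma'\circ\iota_Y)_*\colon Y'\to X'
\]
of $\cC$. We have
\[
gf-\id=\bigl(\pi_X\circ(\Gamma'\circ\Gamma-\Delta_X)\circ\iota_X\bigr)_*,
\]
which lies in $\cI$ by Lemma \ref{lem:negligible}.\ref{neg1}. Likewise, $fg-\id\in\cI$. Transposing these two relations shows that $g^t$ and $f^t$ are mutually inverse modulo $\cI'$. So the second hypothesis holds as well.

By Lemma \ref{lem:glue} and \eqref{eq:product}, the abelian varieties $JX=JX'$ and $JY=JY'$ are isomorphic modulo $\cJ$. The category of abelian varieties is idempotent complete, so assertion \ref{main1} follows from Lemma \ref{lem:split}. Assertion \ref{main2} follows from Proposition \ref{prop:Z1} and Lemma \ref{lem:minimal}.\ref{min2}, and assertion \ref{main3} from Proposition \ref{prop:component}.\ref{comp1}.
\end{proof}

\section{Cubic threefolds and their products}\label{sec:cubic}

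This section contains the proofs of Theorem \ref{thm:cubic} and Corollary \ref{cor:products}. We first show that a cubic threefold cannot be deformed while four dimensions of its intermediate Jacobian stay fixed.

\subsection{Cubic threefolds with a prescribed isogeny factor}

Let $S=\CC[x_0,\dotsc,x_4]$, let $f\in S^3$ define a smooth cubic threefold $Y_f$, and let $R_f=S/(\partial f/\partial x_0,\dotsc,\partial f/\partial x_4)$ be its Jacobian ring. We recall the theorems of Macaulay and Griffiths, see \cite[Chapter 6]{Voi03}. The space $R_f^5$ has dimension one, and the pairings $R_f^k\times R_f^{5-k}\to R_f^5$ are perfect. There are isomorphisms
\[
F^2\rH^3(Y_f,\CC)=\rH^{2,1}(Y_f)\cong R_f^1,\qquad \rH^{1,2}(Y_f)\cong R_f^4.
\]
Under these, the derivative of the Hodge filtration in the direction of a cubic form $\xi$ is multiplication by $\xi$, up to a non-zero scalar.

\begin{lemma}\label{lem:rank}
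If $\xi\in R_f^3$ is non-zero, then the multiplication map $\xi\colon R_f^1\to R_f^4$ has rank at least two.
\end{lemma}

\begin{proof}
Identify $R_f^5$ with $\CC$. The rank in question is that of the symmetric bilinear form $(a,b)\mapsto\xi ab$ on $R_f^1=S^1$. Suppose that it is at most one. Then there is a vector $p\in\CC^5$ such that $\xi ab=a(p)b(p)$ for all $a,b\in S^1$. By linearity, $\xi q=q(p)$ for all $q\in S^2$. The partial derivatives of $f$ are zero in $R_f$, so they all vanish at $p$. Since $Y_f$ is smooth, $p=0$. Thus $\xi R_f^2=0$, and $\xi=0$ by Macaulay duality.
\end{proof}

\begin{proposition}\label{prop:rigid}
Let $B$ be an abelian variety of dimension at least four. Up to isomorphism, there are at most countably many smooth cubic threefolds $Y$ such that $B$ is an isogeny factor of $JY$.
\end{proposition}

\begin{proof}
Fix a smooth cubic form $f$ and a subspace $W\subset S^3$ that maps isomorphically to $R_f^3$. Let $U$ be a ball around $f$ in $f+W$, so small that for all $u\in U$ the cubic $Y_u$ is smooth and $W\to R_u^3$ is an isomorphism. The action map $\mathrm{GL}_5(\CC)\times U\to S^3$ is a submersion, so its image is open. Countably many such open sets cover the space of smooth cubic forms. It is therefore enough to show that $B$ is an isogeny factor of $JY_u$ for only countably many $u\in U$.

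Identify all the groups $\rH^3(Y_u,\QQ)$, $u\in U$, with a fixed vector space $H$ by parallel transport. A homomorphism $B\to JY_u$ with finite kernel gives an injective linear map $\lambda\colon\rH_1(B,\QQ)\to H$ such that the subspace
\[
V_\lambda=\lambda_\CC\bigl(F^0\rH_1(B,\CC)\bigr)\subset H_\CC
\]
is contained in $F^2\rH^3(Y_u,\CC)$. Here $\dim V_\lambda=\dim B\geq4$. There are countably many injective linear maps $\lambda$. For each of them, the set
\[
U_\lambda=\{u\in U\mid V_\lambda\subset F^2\rH^3(Y_u,\CC)\}
\]
is a closed analytic subset of $U$. It suffices to show that $U_\lambda$ is discrete.

Suppose that it is not. Then the reduced space $U_\lambda$ has a smooth point $u$ with a non-zero tangent vector $\xi\in W\cong R_u^3$. The elements of $V_\lambda$ are flat sections that remain in $F^2$ along $U_\lambda$, so the derivative of the Hodge filtration in the direction $\xi$ kills $V_\lambda$. As $\dim R_u^1=5$, the map $\xi\colon R_u^1\to R_u^4$ has rank at most one. This contradicts Lemma \ref{lem:rank}.
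\end{proof}

\begin{remark}\label{rem:sharp}
Proposition \ref{prop:rigid} fails for $\dim B=3$. Consider the cubics
\[
c(x_0,x_1,x_2)+x_3^3+x_4^3=0,
\]
where $c$ defines a smooth plane cubic. They form a non-isotrivial family. Multiplying $x_3$ and $x_4$ by a primitive cube root of unity $\zeta$ gives an automorphism. It acts on $\rH^{2,1}$ with the eigenvalue $\zeta^2$ of multiplicity three and the eigenvalue $1$ of multiplicity two. Hence $(\CC/\ZZ[\zeta])^3$ is an isogeny factor of all their intermediate Jacobians. The bound four in Proposition \ref{prop:component} is thus exactly what the argument below needs.
\end{remark}

\subsection{Stable birational classes of cubic threefolds and of products}

\begin{proof}[Proof of Theorem \ref{thm:cubic}]
By Voisin's theorem \cite[Theorem 1.7]{Voi17}, a smooth cubic threefold is universally $\CH_0$-trivial if and only if the minimal class of its intermediate Jacobian is algebraic. Hence the minimal class of $JX$ is not algebraic, and $B=G(JX)$ has dimension at least four by Proposition \ref{prop:component}.\ref{comp2}. Let $Y$ be a smooth cubic threefold that is stably birational to $X$. By Theorem \ref{thm:main}.\ref{main3}, $B$ is isogenous to the abelian subvariety $G(JY)$ of $JY$. Proposition \ref{prop:rigid} leaves only countably many possibilities for $Y$.
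\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:products}]
Put $A_i=JX_i$. By Lemma \ref{lem:minimal}, the ring $\End(A_i)/\cJ$ is finite and non-zero. Let $c_i\geq2$ be its cardinality. If $X=\prod_kX_k^{n_k}$, then $JX=\prod_kA_k^{n_k}$. Since $\Hom(A_i,A_k)=0$ for $k\neq i$, we have
\[
\bigl|\Hom(A_i,JX)/\cJ\bigr|=c_i^{\,n_i}.
\]
The left hand side does not change when $JX$ is multiplied by a direct factor of a product of Jacobians. By Theorem \ref{thm:main}.\ref{main1}, the stable birational class of $X$ therefore determines every $n_i$. (If all $n_k$ are zero, replace the point $X$ by $\PP^3$.)

By Larsen and Lunts \cite{LL}, the group $K_0(\mathrm{Var}_\CC)/(\mathbb L)$ is free on the stable birational classes of connected smooth projective varieties. Hence the monomials in the $[X_i]$ are linearly independent over $\ZZ$.

Finally, let $(X_1,\dotsc,X_r)$ be a very general tuple of cubic threefolds. Their minimal classes are not algebraic by \cite[Theorem 1.3]{EGFS}. Their intermediate Jacobians are simple, because the monodromy group of the family of smooth cubic threefolds is Zariski dense in the symplectic group \cite{Bea}. They are pairwise non-isogenous by Proposition \ref{prop:rigid}.
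\end{proof}

\section{Stably birational varieties of arbitrary dimension}\label{sec:higher}

To prove Theorem \ref{thm:higher}, we apply Section \ref{sec:corr} to the whole motive rather than to $\rH_3$. The only new point is that the endomorphism ring modulo negligible correspondences is no longer finite.

\begin{proof}[Proof of Theorem \ref{thm:higher}]
Consider the category of smooth projective varieties of dimension $n$, with correspondences modulo homological equivalence as morphisms. Let $\cI$ be the image of the ideal of negligible correspondences, and let $\cI'$ be its transpose. The varieties $X$ and $Y$ are isomorphic modulo $\cI$ by Lemma \ref{lem:negligible}.\ref{neg2}. By transposition, they are also isomorphic modulo $\cI'$.

The ring $R=\End(X)$ is a subgroup of $\rH^{2n}(X\times X,\ZZ)$, so it is finitely generated as a group. Choose $x\in X(\CC)$ and put $\varepsilon=[X\times x]$, which lies in $\cI'$. By Lemma \ref{lem:negligible}.\ref{neg3}, we have $N(\id-\varepsilon)\in\cI$ for some $N>0$. Any $r\in R$ can be written as
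\[
r=(\id-\varepsilon)r+\varepsilon r.
\]
The first summand is torsion modulo $\cI$, and the second lies in $\cI'$. So the torsion subgroup of $R/\cI$ maps onto $R/(\cI+\cI')$.

Lemma \ref{lem:glue} now shows that $X$ and $Y$ are isomorphic modulo $\cI\cI'$. Let $\cP$ be the class of motives $M_{\mathrm{hom}}(V)(1)$, with $V$ smooth projective of dimension $n-2$. It is closed under finite direct sums. By Lemma \ref{lem:product}, every element of $\cI\cI'$ factors through an object of $\cP$. The theorem follows from Lemma \ref{lem:split}.
\end{proof}

\end{document}
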